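\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\C}{\mathbb C}\nc{\Q}{\mathbb Q}\nc{\Z}{\mathbb Z}\nc{\A}{\mathbb A}
\nc{\Gm}{\mathbb G_m}\nc{\Ga}{\mathbb G_a}
\nc{\bG}{\mathbf G}\nc{\bT}{\mathbf T}\nc{\bW}{\mathbf W}
\nc{\bL}{\mathbf\Lambda}\nc{\bt}{\mathbf t}\nc{\bc}{\mathbf c}
\nc{\fg}{\mathfrak g}\nc{\ft}{\mathfrak t}\nc{\fk}{\mathfrak k}
\nc{\fb}{\mathfrak b}\nc{\fn}{\mathfrak n}\nc{\fr}{\mathfrak r}\nc{\fh}{\mathfrak h}
\nc{\cC}{\mathcal C}\nc{\cI}{\mathcal I}\nc{\cJ}{\mathcal J}\nc{\cM}{\mathcal M}
\nc{\cO}{\mathcal O}\nc{\cP}{\mathcal P}\nc{\cV}{\mathcal V}\nc{\cX}{\mathcal X}
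\nc{\cY}{\mathcal Y}\nc{\cZ}{\mathcal Z}
\nc{\Loc}{\on{Loc}}\nc{\BPS}{\on{BPS}}\nc{\IC}{\on{IC}}\nc{\Crit}{\on{Crit}}
\nc{\ad}{\on{ad}}\nc{\Aut}{\on{Aut}}\nc{\sgn}{\on{sgn}}\nc{\vol}{\on{vol}}
\nc{\res}{\on{res}}\nc{\Fr}{\on{Fr}}\nc{\Tors}{\on{Tors}}\nc{\Spec}{\on{Spec}}
\nc{\wt}{\widetilde}\nc{\ot}{\otimes}\nc{\la}{\langle}\nc{\ra}{\rangle}
\nc{\quot}{/\!\!/}

\title{Loop Spaces and Langlands Duality for Seifert Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conjecture of Safronov asserts that the character stacks of a closed oriented three-manifold for two Langlands dual groups have the same BPS cohomology. We prove it for all complex semisimple groups and all Seifert manifolds with orientable base. The character stack of such a manifold is a twisted loop space, and the Jordan decomposition of loops introduced by Ben-Zvi and Nadler cuts it into critical loci of explicit functions. This leads to a formula for BPS cohomology in terms of smooth moduli of Higgs bundles on an orbifold curve. We count points on these moduli by $p$-adic integration. The Seifert invariants then become local conditions in the cohomology of a torus over a $p$-adic curve, and Langlands duality becomes Poincar\'e duality.
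\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ben-Zvi and Nadler~\cite{BN} showed that the loop space of a stack can be taken apart like an algebraic group, by Jordan decomposition. A loop has a semisimple part, which singles out a centralizer, and a unipotent part, which is an infinitesimal symmetry. They also observed that the unipotent part does not notice when the circle is twisted by a rotation of finite order. For local systems on the M\"obius strip, these two observations produce the Langlands parameter spaces of real groups.

The M\"obius strip is a circle fibration over an interval with an orbifold point. In this paper we go up one dimension, to circle fibrations over orbifold surfaces. We use the same two observations to prove Langlands duality for the Donaldson--Thomas theory of these three-manifolds.

The results are stated in two parts below: first the duality itself, and then the two theorems on Higgs bundles from which it follows.

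In Section~\ref{background}, we recall BPS sheaves and compute their cohomology for functions built from a moment map.

In Section~\ref{loops}, we apply Jordan decomposition to bring the character stack of a Seifert manifold into that form.

In Section~\ref{arithmetic}, we compare the answers for dual groups.

\medskip
\noindent{\em Sheaf conventions.}
Until Section~\ref{arithmetic} we work over $\C$ with rational coefficients. Functors are derived, and the vanishing cycle functor $\varphi$ is normalized to preserve perverse sheaves. We write $X/K$ for a quotient stack and $X\quot K$ for a good quotient. A point is {\em stable} if its orbit is closed and its stabilizer is finite. Reductive groups may be disconnected. Dimensions are locally constant functions, and shifts by them are taken on each component.

\medskip
\noindent{\em Seifert notation.}
A {\em Seifert manifold} will mean a closed connected oriented three-manifold $M$ with a Seifert fibration over an orientable base $\Sigma$. It is obtained from $\Sigma^\circ\times S^1$, where $\Sigma^\circ$ has genus $g$ and boundary circles $c_1,\dots,c_n$, by attaching solid tori with meridians $a_ic_i+b_ih$. Here $h$ is the class of $S^1$, and $a_i>0$ and $b_i$ are coprime. We put $e=\sum b_i/a_i$. Adding a pair $(1,0)$ does not change $M$, so we assume that $n$ is even and $n\ge4$.

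\medskip
\noindent{\em Lie notation.}
Let $G$ be a connected semisimple group, with maximal torus $T$, cocharacter lattice $\Lambda$ and Weyl group $W$. Let $G^\vee$ be its Langlands dual. The Killing form $\la\,,\ra$ identifies $\fg$ with $\fg^*$ and $\ft$ with $\ft^\vee$. Boldface denotes $n$-th powers, so that $\bG=G^n$, $\bL=\Lambda^n$, $\bt=\ft^n$ and so on, and we put $\bc=\bt\quot\bW$. The tuples $a=(a_i)$ and $b=(b_i)$ act on these factor by factor.

\subsection{Langlands duality for three-manifolds}

Let $\Loc_G(M)$ be the stack of $G$-local systems on a closed oriented three-manifold $M$, and let $p$ be its map to the character variety. This stack is the critical locus of the Chern--Simons functional, and so carries a perverse sheaf $\varphi_M$ of vanishing cycles. We use the canonical orientation given by Reidemeister torsion~\cite{NS}.

\begin{defn}[\cite{BDIKP}]
The {\em BPS sheaf} of $M$ is the perverse sheaf ${}^p\mathcal H^0(p_*\varphi_M)$. Its cohomology is the {\em BPS cohomology} $\BPS_G(M)$.
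\end{defn}

This finite-dimensional graded vector space is a sheaf-theoretic count of irreducible local systems, with corrections from the reducible ones. Safronov conjectured that it does not change when $G$ is replaced by $G^\vee$; see \cite[Section~10.3]{BDIKP} and \cite[Conjecture~6.2]{D}. The conjecture is the counterpart in Donaldson--Thomas theory of the duality for skein modules proposed by Ben-Zvi, Gunningham, Jordan and Safronov~\cite{Jor}. Our main result is the following.

\begin{thm}\label{main}
For every Seifert manifold $M$ and every connected semisimple group $G$, there is an isomorphism of graded vector spaces
$$\BPS_G(M)\simeq\BPS_{G^\vee}(M).$$
\end{thm}

The theorem covers the three-torus, all oriented circle bundles over oriented surfaces, all Brieskorn homology spheres, and all spherical space forms.

For the three-torus, Kaubrys~\cite{Ka} proved the conjecture for $SL_r$ with $r$ prime, and further pairs of groups are treated in work of Hennecart and Kinjo announced in~\cite{D}. Kinjo~\cite{K2} described the BPS cohomology of $\Sigma\times S^1$ in two-dimensional terms, investigated the analogous description for Seifert manifolds, and related it to conjectural forms of the topological mirror symmetry of Hausel and Thaddeus~\cite{HT}. For finite subgroups of $SU(2)$, Kojima and Tachikawa~\cite{KT} conjectured, and Jin and Wang~\cite{JW} proved, that there are equally many conjugacy classes of homomorphisms to $G$ and to $G^\vee$.

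\begin{remark}
When $\pi_1(M)$ is finite, $\BPS_G(M)$ has a basis indexed by the local systems with finite automorphism group. For the Poincar\'e sphere, the irreducible symplectic representations have dimensions $2,2,4,6$ and the orthogonal ones have dimensions $1,3,3,4,5$. For $Sp_{2r}$ and $SO_{2r+1}$, the theorem then says that the odd part of $(1+t)(1+t^3)^2(1+t^4)(1+t^5)$ is $t(1+t^2)^2(1+t^4)(1+t^6)$.
\end{remark}

\begin{remark}
The isomorphism comes from an equality of Betti numbers and is not canonical. The proof depends on the circle action, and we make no claim about manifolds without one.
\end{remark}

\subsection{Orbifold Higgs bundles}\label{intro higgs}

Let $C$ be a smooth projective curve of genus $g$, with a set $D=\{v_1,\dots,v_n\}$ of marked points. Fix a sufficiently divisible integer $N$, and let $\cC$ be the orbifold obtained by giving each $v_i$ isotropy of order $N$. A $G$-bundle on $\cC$ has an orbifold holonomy $x_i$ acting on its fiber at $v_i$.

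By a Higgs bundle on $C$ or $\cC$ we mean a $G$-bundle $E$ with a section of $\ad E\ot\Omega^1(\log D)$. Let $\bt^\circ\subset\bt$ consist of the tuples of regular elements $\lambda_i$ such that $\sum_i\omega(w_i\lambda_i)\neq0$ for every fundamental weight $\omega$ and all $w_i\in W$. We call a Higgs bundle {\em generic} if the class of its residues lies in $\bc^\circ=\bt^\circ/\bW$.

\begin{defn}
Let $\cY_G$ be the stack of generic Higgs bundles on $\cC$ together with an automorphism $s$ such that $s^N=1$ and
$$x_i^{a_i}\,s(v_i)^{b_i}=1\qquad(1\le i\le n).$$
\end{defn}

We will see that $\cY_G$ is a Deligne--Mumford stack, smooth over $\bc^\circ$ of even relative dimension $2d$. Theorem~\ref{main} is an immediate consequence of the next two results.

\begin{thm}\label{sign theorem}
The shifted cohomology groups $H^{*+2d}$ of the fibers of $\cY_G\to\bc^\circ$ form a local system whose monodromy factors through $\bW$. If $V_G$ is the resulting graded representation of $\bW$, then
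$$\BPS_G(M)\simeq(V_G\ot\sgn)^{\bW}.$$
\end{thm}

\begin{thm}\label{mirror theorem}
The graded representations $V_G$ and $V_{G^\vee}$ of $\bW$ are isomorphic.
\end{thm}

The proof of Theorem~\ref{sign theorem} has two steps. The first is the Jordan decomposition of~\cite{BN}. Its outcome is a form of Kinjo's multiplicative dimensional reduction~\cite{K2}, for which we give a direct proof with explicit charts. The second step moves the value of a moment map to a generic point. Its model is the formula of Hausel, Letellier and Rodriguez-Villegas~\cite{HLV} for Kac polynomials.

For Theorem~\ref{mirror theorem} we follow the method of $p$-adic integration of Groechenig, Wyss and Ziegler~\cite{GWZ1,GWZ2}, including their use of unramified twists of Hitchin fibers. The additional point is that Dehn filling has an arithmetic meaning. If $F$ is a $p$-adic field with uniformizer $\varpi$, then $\Spec F((z))$ behaves like a two-torus over the residue field, with coordinates $\varpi$ and $z$. Filling along the slope $(a,b)$ amounts to allowing only torsors built from the monomial $\varpi^az^{-b}$. This local condition is self-dual for every slope.

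\section{Vanishing cycles and moment maps}\label{background}

\subsection{BPS sheaves}

We collect the four facts about $\varphi_M$ and its pushforward that we will use.

\smallskip
(B1) The derived enhancement of $\Loc_G(M)$ is $(-1)$-shifted symplectic~\cite{PTVV}, so $\Loc_G(M)$ is a d-critical stack~\cite{Joy,BBBJ}. Thus whenever a space smooth over $\Loc_G(M)$ is embedded in a manifold $U$ with ideal $I$, we are given a function on $U$ modulo $I^2$ and constants. To obtain it, extend the universal flat connection locally to a holomorphic family of connections parametrized by $U$, and evaluate the Chern--Simons functional. (The two descriptions may be compared on the formal neighborhood of a point $\rho$. There the derived stack is the Maurer--Cartan space of $\Omega^*(M,\ad\rho)$ with the constant form $\int_M\la\,,\ra$, which is the critical locus of that functional.)

\smallskip
(B2) The canonical line bundle of this d-critical stack has fiber
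$$\big(\det H^0(M,\ad\rho)\ot\det H^1(M,\ad\rho)^*\big)^{\ot2}\simeq\det H^*(M,\ad\rho)$$
at $\rho$. Reidemeister torsion trivializes it, and the orientation is the resulting square root $\cO$ \cite{NS}. A {\em chart} is a complex $K$-manifold $U$ with an invariant function $f$, such that $\Crit(f)/K$ is open in $\Loc_G(M)$ and $f$ represents the d-critical structure. A volume form on $U/K$ gives a second trivialization. At each point, it is the square of the volume form divided by the determinant of the nondegenerate part of the Hessian of $f$. On the chart, $\varphi_M$ is $\varphi_f\Q[\dim U/K]$ twisted by the local system of square roots of the ratio of the two trivializations~\cite{BBDJS,BBBJ}.

\smallskip
(B3) Let a reductive group $K$ act on a smooth variety $U$, with good quotient $p:U/K\to Z$. Write $\IC^\circ_Z$ for the intermediate extension of the shifted constant sheaf from the stable locus, which may be empty. Suppose that the tangent space of $U/K$ at each closed point is a self-dual representation of the stabilizer. Then $p_*$ commutes with vanishing cycles of functions on $Z$, and
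$${}^p\mathcal H^0\big(p_*\Q[\dim U/K]\big)=\IC^\circ_Z.$$
See \cite{K1} and \cite[Sections~5 and~7]{BDIKP}.

\smallskip
(B4) Suppose that the tangent spaces at all closed points of $\Loc_G(M)$ are self-dual. If the stabilizer of a closed point $\rho$ contains a nontrivial central torus acting trivially on $H^1(M,\ad\rho)$, then the BPS sheaf vanishes at $\rho$ \cite[Proposition~7.2.9]{BDIKP}.

\subsection{Hamiltonian families}

In this subsection, $K$ is any reductive group with a nondegenerate invariant form on $\fk$. We let $T$ be a maximal torus of $K$, and assume that $W_K=N_K(T)/T$ acts faithfully on $\ft$. The determinants on $\ft$ and on $\fk$ define characters $\sgn$ and $\det_\fk$ of $W_K$ with values in $\pm1$.

Recall that a quasi-projective $\Gm$-variety is {\em semiprojective} if its fixed locus is proper and every point has a limit under $t\to0$.

\begin{defn}
A {\em Hamiltonian family} is a smooth variety $X$ with commuting actions of $K$ and $\Gm$, and $K$-equivariant maps $\hbar:X\to\A^1$ and $\mu:X\to\fk$ of weight one, such that:
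\begin{enumerate}
\item $\hbar$ is smooth, and its fibers $X_\hbar$ carry invariant symplectic forms with moment map $\mu$;
\item a good quotient $X\quot K$ exists and is semiprojective.
\end{enumerate}
\end{defn}

We attach an object to each of the fibers $X_1$ and $X_0$. Fix an invariant quadratic form $\kappa$ on $\fk$, possibly degenerate, and consider
$$f(x,\psi)=\la\mu(x),\psi\ra+\kappa(\psi)\qquad\text{on}\qquad Z_1=(X_1\times\fk)\quot K.$$
Fix also a nonempty $W_K$-stable open set $\ft^\circ\subset\ft$ on which $W_K$ acts freely, and assume that the points of $X_0$ with $\mu\in\ft^\circ$ have finite stabilizers. These points are stable, since a semisimple adjoint orbit is closed. Put
$$\cY=\big(X_0\cap\mu^{-1}(\ft^\circ)\big)/T.$$
It is smooth over $\ft^\circ$, of relative dimension $2d=\dim X_0-\dim K-\dim T$.

\begin{thm}\label{hamiltonian}
\begin{enumerate}
\item The cohomology of the fibers $\cY_\lambda$ is pure and forms a constant local system on $\ft^\circ$. In particular, $W_K$ acts on $V=H^{*+2d}(\cY_\lambda)$.
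\item The vanishing cycles of $\IC^\circ_{Z_1}$ with respect to $f$, at all critical values, are supported where $f=0$ and both $\mu$ and $\psi$ are nilpotent.
\item We have $H^*(Z_1,\varphi_f\IC^\circ_{Z_1})\simeq(V\ot\sgn\ot\det_\fk)^{W_K}$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $Z=(X\times\fk)\quot K$. It maps to $\fk\quot K=\ft\quot W_K$ through $\psi$. Let $\wt Z$ be its base change to $\ft$, and write $y$ for the coordinate in $\ft$. Let $\cI$ be the intermediate extension of the shifted constant sheaf from the open subset of $\wt Z$ where the point of $Z$ is stable and $y$ has trivial stabilizer. Then $\cI$ is $W_K$-equivariant, and the invariant part of its pushforward to $Z$ is $\IC^\circ_Z$. We study $\cI$ through a resolution which has no $W_K$-symmetry.

{\em Step 1: the resolution.} Choose a Borel subgroup $B\supset T$ of the identity component of $K$, with nilradical $\fn$. The stack
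$$(X\times\fb)/B=\big(X\times(K\times^B\fb)\big)/K$$
maps to $\wt Z$, with $y=\psi\bmod\fn$. Only finitely many nontrivial subtori occur as identity components of stabilizers for the action of $T$ on $X\times\fb$. Choose a character $\xi$ of $T$ which is nontrivial on each of them and defines an ample line bundle on $K/B$. Let $\cZ\subset(X\times\fb)/B$ be the semistable locus for this line bundle, relative to $Z$.

The stabilizer of a closed point of $\cZ$ is a reductive subgroup of $B$. Its identity component is therefore a torus, which we may conjugate into $T$. Semistability forces $\xi$ to be trivial on this torus, so the torus is trivial. Hence all stabilizers in $\cZ$ are finite. Thus $\cZ$ is a smooth Deligne--Mumford stack, and $r:\cZ\to\wt Z$ is proper. Every point above a stable point of $Z$ is semistable, so $r$ is the coarse moduli map over the open set used to define $\cI$. By the decomposition theorem, $\cI$ is a direct summand of $r_*\Q[\dim\cZ]$.

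{\em Step 2: critical points.} Introduce parameters $\lambda\in\ft$ and $t\in\A^1$, and consider
$$\Phi=\la\mu,\psi\ra-\la\lambda,y\ra+t\kappa(y)\qquad\text{on}\qquad\cZ\times\ft\times\A^1.$$
We regard it as a family of functions over the space $P$ of triples $(\lambda,t,\hbar)$. At a relative critical point, the derivative along $X_\hbar$ vanishes, which says that $\psi\cdot x=0$. Since also $[\psi,\psi]=0$, the element $\psi\in\fb$ is an infinitesimal automorphism of $(x,\psi)$. Stabilizers are finite, so $\psi=0$. The remaining equations say that $\mu\in\lambda+\fn$.

Write $\kappa(y)=\la\kappa'(y),y\ra$ with $\kappa'$ linear. Then
$$\Phi=v(\psi),\qquad v=\la\mu-\lambda+t\kappa'(y),\,\cdot\,\ra\in\fb^*.$$
At a critical point, $x$ has finite stabilizer in $B$, so $(v,\psi,\lambda,t,\hbar)$ is a submersion. Thus $\Phi$ is pulled back from the pairing on $\fb^*\times\fb$ by a map smooth relative to $P$. The vanishing cycles of that pairing are one-dimensional, with trivial action of the connected group $GL(\fb)$. It follows that $\varphi_\Phi\Q[\dim\cZ-1]$ commutes with restriction to the fibers over $P$. It also follows that it is the constant sheaf $\Q[2d]$ on $\cY^+\times\A^1$, where
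$$\cY^+=\{\psi=0,\ \mu\in\fb\}\subset\cZ.$$

{\em Step 3: constancy.} By Step 2, the map $\pi=(\mu\bmod\fn,\hbar)$ from $\cY^+$ to $\ft\times\A^1$ is smooth. It has weight one. The coarse space of $\cY^+$ is projective over $X\quot K$, hence semiprojective. Its core, the locus of points with a limit under $t\to\infty$, is proper. We apply Simpson's compactification~\cite{Si,HV}. From
$$\{(m,\sigma,w)\in\cY^+\times\A^1\times(\ft\times\A^1)\mid\pi(m)=\sigma w\}$$
remove the points with $\sigma=0$ and $m$ in the core, and divide by the action of $\Gm$ on $(m,\sigma)$. The result is smooth and proper over $\ft\times\A^1$, and $\cY^+$ is the complement of the relatively smooth divisor $\sigma=0$.

Hence $\pi_*\Q$ has constant cohomology sheaves and commutes with base change. The fiber over the origin is smooth and has the cohomology of the core, so the cohomology of every fiber is pure. For regular $\lambda$ we have $(\lambda+\fn)/B=\{\lambda\}/T$, so $\cY^+$ restricts to $\cY$ over $\ft^\circ\times\{0\}$. This proves (1).

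The base change maps are natural in the sheaf, so they remain isomorphisms for the summand $\cI$. We conclude that the cohomology of $\varphi_\Phi\cI[-1]$ on the fibers over $P$ is a constant $W_K$-equivariant local system. Call its fiber $V'$.

{\em Step 4: two specializations.} At the $W_K$-fixed point $(\lambda,t,\hbar)=(0,1,1)$ we have $\Phi=f$. The $\Gm$-action makes $Z$ a product over $\hbar\ne0$, so $\IC_Z^\circ[-1]$ restricts to $\IC^\circ_{Z_1}$. Step 2 now gives (2), and taking invariants gives
$$(V')^{W_K}\simeq H^*(Z_1,\varphi_f\IC^\circ_{Z_1}).$$

Over $\ft^\circ\times\{0\}\times\{0\}$, the critical locus lies above the stable locus of $X$. There $r_*\Q[\dim\cZ]=\cI$, because the Grothendieck--Springer map is small. So $\varphi_\Phi\cI[-1]$ is the constant sheaf $\Q[2d]$ on the coarse space of $\cY$, and it remains to find its equivariant structure.

Since $\mu$ is smooth on the stable locus, this sheaf is pulled back along $(\mu,\lambda)$ from the Fourier transform of the intersection complex of $\fk\times_{\fk\quot K}\ft$. Its equivariant structure therefore differs from the obvious one by a character $\epsilon$ of $W_K$ depending only on $K$. On the Weyl group of the identity component, $\epsilon$ is the sign by which Fourier transform twists the Springer action~\cite{HK}. An element normalizing $B$ acts on $X\times\fb$ itself, and acts on $\fb^*\times\fb$ through $GL(\fb)$, so $\epsilon$ is trivial on it. Such an element has the same determinant on $\fk$ as on $\ft$. These two kinds of elements generate $W_K$, so $\epsilon=\sgn\ot\det_\fk$ and $V'\simeq V\ot\epsilon$. This proves (3).
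\end{proof}

\section{Character stacks as twisted loop spaces}\label{loops}

From now on $M$ is a Seifert manifold.

\subsection{Loops in the character stack of a surface}

Choose a base point on each boundary circle of $\Sigma^\circ$. Let $R$ be the affine variety of $G$-local systems on $\Sigma^\circ$ trivialized at these points. It has an action of $\bG$, and the boundary monodromies give an equivariant map $c:R\to\bG$.

Local systems on $\Sigma^\circ\times S^1$ are loops in $R/\bG$, that is, pairs $(\rho,h)\in R\times\bG$ with $h\cdot\rho=\rho$. If $\gamma_i$ is the core of the $i$-th solid torus, then $h=\gamma_i^{a_i}$ and $c_i=\gamma_i^{-b_i}$ in that solid torus. Thus
\begin{equation}\label{twisted loops}
\Loc_G(M)=\{(\rho,\gamma)\in R\times\bG\mid\gamma^a\cdot\rho=\rho,\ c(\rho)=\gamma^{-b}\}/\bG.
\end{equation}

At a closed point of $\Loc_G(M)$, the image of $\pi_1(M)$ has reductive closure, and $h$ is central in it. So $h$ and the $\gamma_i$ are semisimple. The $h$-invariants in $\ad\rho$ form an orthogonal local system $\fh$ on the orbifold $\Sigma$, and the complement of $\fh$ is acyclic on every fiber of $M\to\Sigma$. Write
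$$H^0(\Sigma,\fh)=\fr,\qquad H^1(\Sigma,\fh)=E,\qquad H^2(\Sigma,\fh)=\fr^*.$$
Here $\fr$ is the Lie algebra of the stabilizer, and the cup product makes $E$ symplectic.

The Leray spectral sequence for $H^*(M,\ad\rho)$ has two rows, both equal to $H^*(\Sigma,\fh)$. Its only differential $\fr\to\fr^*$ is the product with the Euler class, namely $\pm e\la\,,\ra$. The Killing form is nondegenerate on $\fr$, so
\begin{equation}\label{tangent}
H^1(M,\ad\rho)\simeq E\oplus\fr\ \text{ if }e=0,\qquad H^1(M,\ad\rho)\simeq E\ \text{ if }e\neq0.
\end{equation}

\begin{lemma}\label{support}
Under the map to $\bG\quot\bG$ given by $\gamma$, the support of the BPS sheaf lands in a finite set of classes of finite order.
\end{lemma}

\begin{proof}
By \eqref{tangent}, the tangent spaces at closed points are self-dual. Suppose $h$ has infinite order at a closed point. The closure of the group it generates contains a nontrivial torus. This torus is central in the stabilizer and acts trivially on $\fh$, hence on \eqref{tangent}. By (B4), the point is not in the support. So the image of the support is a constructible set of torsion classes, and is therefore finite.
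\end{proof}

We take $N$ divisible by the orders of these classes.

\subsection{Fixed semisimple part}

Fix $\gamma\in\bT$ with $\gamma^N=1$, and let $K\subset\bG$ be its centralizer. Then $W_K$ is the stabilizer $\bW_\gamma$. Call an element of $\fk$ {\em small} if its image in $\fk\quot K$ lies in a sufficiently small neighborhood of the origin. Let
$$R_\gamma=\{\rho\in R\mid\gamma^a\cdot\rho=\rho,\ c(\rho)=\gamma^{-b}\exp(\mu)\text{ with }\mu\in\fk\text{ small}\}.$$
This is an extended moduli space in the sense of Jeffrey~\cite{Je}, and $\mu$ is a $K$-equivariant function on it. The following is the Jordan decomposition of \eqref{twisted loops}.

\begin{prop}\label{jordan}
The part of $\Loc_G(M)$ lying over a small neighborhood of the class of $\gamma$ is analytically isomorphic to
$$\{(\rho,\psi)\in R_\gamma\times\fk\mid\psi\text{ small},\ \psi\cdot\rho=0,\ \mu(\rho)+\tfrac ba\psi=0\}/K.$$
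\end{prop}

\begin{proof}
The map $\psi\mapsto\gamma\exp(\psi/a)$ identifies the small part of $\fk/K$ with the part of $\bG/\bG$ over such a neighborhood. Embed $R$ equivariantly in a representation of $\bG$. For small $\psi$, the operator $\gamma^a\exp(\psi)-1$ is invertible on the nontrivial eigenspaces of $\gamma^a$. On the invariants of $\gamma^a$, it is $\psi$ times an invertible operator. So the first equation of \eqref{twisted loops} is equivalent, scheme-theoretically, to $\gamma^a\cdot\rho=\rho$ and $\psi\cdot\rho=0$. The second equation becomes $\mu=-\frac ba\psi$.
\end{proof}

As on the M\"obius strip in~\cite{BN}, the exceptional fibers place no condition on the infinitesimal part $\psi$, since it can be divided by $a$.

Next we place $R_\gamma$ in a Hamiltonian family. Over $\bt^\circ$, the residues of a generic Higgs bundle reduce its fibers at $D$ to $\bT$, and the elements $x_i$ and $s(v_i)$ lie in $T$. Since $a_i$ and $b_i$ are coprime, we obtain
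\begin{equation}\label{sectors}
\cY_G\times_{\bc^\circ}\bt^\circ=\coprod_{\gamma\in\bT,\ \gamma^N=1}\cY_\gamma,
\end{equation}
where $\cY_\gamma$ is the locus on which $s|_D=\gamma^a$ and $x=\gamma^{-b}$.

\begin{prop}\label{de rham}
There is a Hamiltonian family $X_\gamma$ for $K$ with the following properties.
\begin{enumerate}
\item The locus where $\hbar=1$ and $\mu$ is small is analytically isomorphic to $R_\gamma$, compatibly with $K$ and $\mu$.
\item The points with $\hbar=0$ and $\mu\in\bt^\circ$ have finite stabilizers, and their quotient by $\bT$ is $\cY_\gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $n$ is even, there is a cyclic cover $\wt C\to C$ of degree $N$, totally ramified over $D$ and unramified elsewhere. If $\Gamma$ is its group, then $\cC=\wt C/\Gamma$.

The stack of semistable $G$-bundles on $\wt C$ with an $\hbar$-connection logarithmic along $D$ has a quasi-projective good moduli space, and satisfies semistable reduction~\cite{FZ}. The moduli space is semiprojective for the action rescaling the connection. Indeed, limits exist by semistable reduction, and the fixed points lie in the zero fiber of the proper Hitchin map~\cite{Fa}.

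Let $X$ classify such objects with a trivialization over $D$. The associated vector bundles with $\hbar$-connection are semistable of degree zero, so their endomorphisms have constant rank. Hence an automorphism which is trivial over $D$ is trivial, and $X$ is a scheme, affine over the moduli space. Its deformations relative to $\hbar$ are governed by
$$\ad E(-D)\longrightarrow\ad E\ot\Omega^1(D).$$
This complex is its own Serre dual and has no $H^0$. So $\hbar$ is smooth, and Serre duality gives the usual symplectic form on its fibers, with the residue as moment map.

Let $X_\gamma\subset X$ consist of the objects which descend to $\cC$ with orbifold holonomy $\gamma^{-b}$ and have an automorphism equal to $\gamma^a$ over $D$. This is the fixed locus of a finite subgroup of $\bG\times\Gamma$ whose centralizer in $\bG$ is $K$. It is therefore smooth over $\A^1$, with symplectic fibers and with residues in $\fk$. By Luna's theorem~\cite{Lu}, $X_\gamma\quot K$ is finite over $X\quot\bG$, hence semiprojective.

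For (1), a logarithmic connection with small residue is put in the form $d+(\text{constant})\,dz/z$ by a unique gauge transformation which is trivial at the pole. Uniqueness makes this compatible with the finite group. We scale the residue $\mu$ so that the monodromy is $\gamma^{-b}\exp(\mu)$. Conversely, these normal forms extend any point of $R_\gamma$ across $D$. The extension is semistable, because the degree of a horizontal parabolic reduction is a sum of small eigenvalues of residues, and so vanishes.

For (2), a generic Higgs bundle on $\cC$ has no reduction to a maximal parabolic compatible with the Higgs field. Otherwise a fundamental weight would give a logarithmic form whose residues do not sum to zero. So it is semistable. A subgroup $\Gm$ or $\Ga$ of its automorphism group would determine such a reduction at the generic point, hence everywhere. So the automorphism group is finite. The identification with $\cY_\gamma$ is now the definition.
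\end{proof}

\subsection{The Chern--Simons function}

Consider on $R_\gamma\times\fk$ the function
$$f=\la\mu,\psi\ra+\sum_i\frac{b_i}{2a_i}\la\psi_i,\psi_i\ra.$$
Since $\mu$ is a moment map, the equations of Proposition~\ref{jordan} are exactly those of $\Crit(f)$. This function is familiar in physics from the reduction of Chern--Simons theory to two dimensions; see~\cite{BT}.

\begin{prop}\label{chart}
Up to a nonzero scalar, $f$ represents the d-critical structure of $\Loc_G(M)$.
\end{prop}

\begin{proof}
By (B1), we must construct, locally on $R_\gamma\times\fk$, a family of connections which extends the universal flat connection on $\Crit(f)$, and compute its Chern--Simons functional.

On the $i$-th solid torus, take a radial coordinate $r$ and angles $\theta,\tau$ dual to $c_i,h$. We drop the index $i$. The form $d\tau-\frac ba\,d\theta$ extends over the core. To the flat connection with holonomy $\gamma$, add
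$$\mathcal A=\psi\,(d\tau-\tfrac ba\,d\theta)+\chi(r)\,(\mu+\tfrac ba\psi)\,d\theta,$$
where $\chi$ is $0$ near the core and $1$ near the boundary. Near the boundary, $\mathcal A=\mu\,d\theta+\psi\,d\tau$.

On $\Sigma^\circ\times S^1$, take the flat connection $\mathcal A_\rho$ given by $\rho$ and its automorphism $\gamma^a$, and add $\Psi\,d\tau$. Here $\Psi$ is a $\gamma^a$-invariant section of $\ad\rho$ on $\Sigma^\circ$. We obtain it by using a partition of unity to patch the constants $\psi_i$ near the boundary with parallel transports of $\psi_1$ in the interior. Over $\Crit(f)$ the section $\Psi$ is horizontal, and the resulting connection is the universal flat one.

The variation of the Chern--Simons functional is $\int\la F_{\mathcal A},\delta\mathcal A\ra$. On $\Sigma^\circ\times S^1$, the curvature is $d_\rho\Psi\wedge d\tau$ and $\delta\mathcal A_\rho$ is closed, so Stokes' theorem gives $\la\psi,\delta\mu\ra$. On the solid tori, the only term of the curvature involving $dr$ is $\chi'(r)(\mu+\frac ba\psi)\,dr\wedge d\theta$. It contributes $\la\mu+\frac ba\psi,\delta\psi\ra$. The sum of the two contributions is $\delta f$.
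\end{proof}

Two sign twists remain to be removed. The first is that of (B2), where we take the volume form on $(R_\gamma\times\fk)/K$ given by the Liouville form of $R_\gamma$.

\begin{lemma}\label{orientation}
The ratio of the two trivializations in {\rm (B2)} is locally constant on the fiber of the character variety over the class of $\gamma$.
\end{lemma}

\begin{proof}
The ratio is an invariant function, so it descends to a continuous function on the quotient. It suffices to show that it takes finitely many values at closed points of the fiber. At such a point $\psi=0$ and $\mu=0$. We compute both trivializations up to factors from a finite set, in the notation of \eqref{tangent}. Let $\omega_E$ be the Liouville form of $E$.

Triangulate $\Sigma$ with the orbifold points among the vertices, and filter $M$ by the preimages of the skeleta. Torsion is multiplicative for filtrations~\cite{Mi}. So the torsion of $M$ is a product of torsions of fiber circles, which depend only on $\gamma$, times the element obtained by cancelling the two rows of the Leray spectral sequence. Poincar\'e duality on $M$ pairs these rows by Poincar\'e duality on $\Sigma$. If $e=0$, the result is $\omega_E^2$, with the copy of $\fr$ in $H^1$ cancelled against $H^0$. If $e\ne0$, it is $\omega_E^2$ divided by the discriminant of $e\la\,,\ra$ on $\fr$.

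In the chart, the tangent space of $R_\gamma$ has a filtration with graded pieces
$$\fk/\fr,\qquad E=\ker(d\mu)/\fk\cdot\rho,\qquad\on{im}(d\mu)=(\fk/\fr)^*.$$
The symplectic form pairs the outer pieces and induces a fixed multiple of the cup product on $E$. The Hessian of $f$ is $\la\delta\mu,\delta\psi\ra+\sum\frac{b_i}{2a_i}\la\delta\psi_i,\delta\psi_i\ra$. It is the sum of a hyperbolic form on $(\fk/\fr)^*\oplus\fk/\fr$ and the form $\frac e2\la\,,\ra$ on $\fr$. So the chart gives the same two expressions.
\end{proof}

The second twist is the character $\det_\fk$ of Theorem~\ref{hamiltonian}.

\begin{lemma}\label{pin}
There is a locally constant function $\eta:R_\gamma\to\{\pm1\}$ such that $\eta(k\cdot\rho)=\det_\fk(k)\,\eta(\rho)$ for all $k\in K$.
\end{lemma}

\begin{proof}
For $\rho\in R_\gamma$, the invariants of $\gamma^a$ in $\ad\rho$ form an orthogonal local system. Its fibers at the base points do not depend on $\rho$, and we identify each of them isometrically with $\C^r$. The holonomies satisfy a relation
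$$\prod_j[A_j,B_j]\prod_ig_i\,x_i\exp(\ad\mu_i)\,g_i^{-1}=1$$
in $O_r$. Here $x_i$ is the image of $\gamma_i^{-b_i}$, and $g_i$ is transport from the $i$-th base point to the first. Fix lifts $\tilde x_i$ to the Pin group. Evaluating the same word in the Pin group gives a locally constant sign $\eta_0(\rho)$.

An element $k\in K$ acts through elements $k_i\in O_r$ commuting with $x_i$. It multiplies $\eta_0$ by the product of the commutators $[\tilde k_i,\tilde x_i]$. The $1$-eigenspace of $x_i$ is the $i$-th factor $\fk_i$ of $\fk$. Let $m_i$ be the dimension of the $(-1)$-eigenspace $Y_i$. The other eigenspaces come in dual pairs, so $k_i$ has determinant one on their sum, and on that sum $x_i$ lies in a torus commuting with $k_i$. Conjugation by $\tilde k_i$ acts on vectors in the Clifford algebra by $\det(k_i)\,k_i$. Applying this to the volume element of $Y_i$ gives
$$[\tilde k_i,\tilde x_i]=\det(k_i)^{m_i}\det(k_i|Y_i)=\det(k_i)^{m_i+1}\det(k_i|\fk_i).$$

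Put $\eta=\eta_0\prod_i\det(g_i)^{m_i+1}$. Since $k$ sends $g_i$ to $k_1g_ik_i^{-1}$, it multiplies $\eta$ by $\det_\fk(k)\det(k_1)^{n+\sum m_i}$. Taking determinants in the relation shows that $\sum m_i$ is even, and $n$ is even by assumption.
\end{proof}

\subsection{Application to BPS cohomology}

\begin{proof}[Proof of Theorem~\ref{sign theorem}]
Apply Theorem~\ref{hamiltonian} to $X_\gamma$ and $f$, and let $V_\gamma$ be the resulting representation of $\bW_\gamma$. By part (1) and \eqref{sectors}, the monodromy factors through $\bW$, and
$$V_G=\bigoplus_{\gamma\bmod\bW}\on{Ind}_{\bW_\gamma}^{\bW}V_\gamma.$$

By Lemma~\ref{support}, $\BPS_G(M)$ is a direct sum of contributions $B_\gamma$ from the same classes. Propositions~\ref{jordan}, \ref{de rham} and~\ref{chart} give a chart near each class, which is a saturated open subset of $X_{\gamma,1}\times\fk$. At a closed point with stabilizer algebra $\fr$, the tangent space of its quotient by $K$ is isomorphic to $TX_{\gamma,1}\oplus\fr$, and so is self-dual. By (B2) and (B3), the BPS sheaf in this chart is $\varphi_f\IC^\circ_{Z_1}$ twisted by a local system. By Theorem~\ref{hamiltonian}(2), the whole support of $\varphi_f\IC^\circ_{Z_1}$ lies in the chart, over the class of $\gamma$. The local system is trivial there by Lemma~\ref{orientation}. Thus
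$$B_\gamma\simeq(V_\gamma\ot\sgn\ot{\det}_\fk)^{\bW_\gamma}.$$

Now apply Theorem~\ref{hamiltonian} to $X_\gamma\times\{\pm1\}$, with $K$ acting on the second factor by $\det_\fk$. This replaces $V_\gamma$ by $V_\gamma\oplus(V_\gamma\ot\det_\fk)$. By Lemma~\ref{pin}, the double cover is equivariantly trivial over the chart, so $B_\gamma$ is replaced by $B_\gamma\oplus B_\gamma$. Comparing graded dimensions gives $B_\gamma\simeq(V_\gamma\ot\sgn)^{\bW_\gamma}$. The theorem follows by Frobenius reciprocity.
\end{proof}

\section{Higgs bundles and arithmetic loops}\label{arithmetic}

In this section we prove Theorem~\ref{mirror theorem}. The spectrum of a local field takes the place of the circle, and tame monodromy takes the place of the semisimple part of a loop.

\subsection{The Hitchin fibration}

Let $\cM\to A$ be the Hitchin fibration for generic Higgs bundles on the ordinary curve $C$. The base $A$ is open in a vector space and is the same for $G$ and $G^\vee$. As in Proposition~\ref{de rham}, generic Higgs bundles are stable. So $\cM$ is a Deligne--Mumford stack, proper over $A$, and smooth over $\bc^\circ$ with symplectic fibers. Let $N_0$ be a common multiple of the orders of its automorphism groups. We take $N$ divisible by every $a_iN_0$.

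The line bundle $\Omega^1(D)$ has even degree greater than $2g$, so the following facts from \cite[Sections~2 and~4]{N} apply.

\smallskip
(H1) There is a smooth commutative group scheme $J$ over $C\times A$, the regular centralizer. Away from the discriminant, it is the twist of $T$ by the cameral cover. The stack $\cP$ of $J$-torsors on $C$ is smooth over $A$. A Kostant section identifies it with an open substack of $\cM$ which is dense in every fiber.

\smallskip
(H2) Over a dense open set $A^\diamond\subset A$, the cameral curve is smooth and connected, and $\cP=\cM$. The identity component of the coarse space of each fiber is then an abelian variety. At a branch point, the monodromy is a reflection $s_\alpha$, and the fiber of $J$ is $\ker(\alpha)\times\Ga$.

\smallskip
(H3) There are homomorphisms $J\to J^\vee$ and $J^\vee\to J$ whose composites are multiplication by a positive integer $N_1$. Here $J^\vee$ is the regular centralizer for $G^\vee$.

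\smallskip
Choose nowhere vanishing translation-invariant relative volume forms on $\cP$ and $\cP^\vee$ which correspond under $J\to J^\vee$. Multiply them by a constant volume form on $A$. By (H1) and (H2), the complement of $\cP$ in $\cM$ has codimension at least two. So we obtain nowhere vanishing volume forms on $\cM$ and $\cM^\vee$.

After base change to $\bt^\circ$, a generic Higgs bundle has a canonical reduction to $T$ on the formal disc at each $v_i$. Modifying this $T$-bundle at $v_i$ defines an action of $\bL$ on $\cM\times_{\bc^\circ}\bt^\circ$. It acts on $\cP$ by translations, so it preserves the volume form. Fix local coordinates $z_i$ at $v_i$. They make the $\bT$-torsor given by the fibers at $D$ equivariant for this action.

On $\cC$ one may modify by any element of $\frac1N\bL$, and this changes the orbifold holonomy by the corresponding element of $\bT[N]=\frac1N\bL/\bL$. Thus generic Higgs bundles on $\cC$ with holonomy $x$ form the twist of $\cM$ by the $\bL$-torsor of logarithms of $x$. This identification preserves automorphisms and their values at $D$.

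\subsection{Loops over a local field}

Spread out all of the above over a subring of $\C$ which is smooth over $\Z$, contains the $N$-th roots of unity, and in which $NN_1|W|$ is invertible. Let $k$ be a finite extension of one of its residue fields, with $q$ elements and characteristic $p$. Lift the map to $k$ to the ring $\cO$ of Witt vectors of $k$. Let $F$ be the fraction field of $\cO$, and $\varpi$ a uniformizer.

Volumes of sets of $F$-points of a stack will always be taken with weight $1/|\Aut|$. We need the orbifold formula of \cite[Section~2]{GWZ2} with generic stabilizers allowed, and so we recall the argument.

\begin{lemma}\label{orbifold}
Let $\cX$ be a smooth separated Deligne--Mumford stack over $\cO$ with a nowhere vanishing volume form, whose automorphism groups have order dividing $N$. Every $F$-point with integral image in the coarse space specializes to a pair $(m,s)$, with $m\in\cX(k)$ and $s\in\Aut(m)$. The points with a given specialization have volume
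$$q^{-w(s)}/|\Aut(m,s)|.$$
Here $w(s)=\sum_jr_j$, where $\exp(2\pi ir_j)$ are the eigenvalues of $s$ on the tangent space and $0<r_j\le1$.
\end{lemma}

\begin{proof}
Gerbes over finite fields are neutral. So the completion of $\cX$ over a $k$-point of the coarse space is the quotient of a formal polydisc by a linear action of a finite \'etale group scheme $\Delta$. An $F$-point is a $\Delta$-torsor over $F$ together with an equivariant map to the open unit polydisc.

The torsor is tame. Since $N$ divides $q-1$, a choice of $\varpi^{1/N}$ identifies such torsors with pairs consisting of a torsor over $k$ and an automorphism of it. These are the pairs $(m,s)$. In an eigenbasis for $s$, the equivariant maps have coordinates $\varpi^{r_j}t_j$ with $t_j\in\cO$. They form a set of volume $q^{-w(s)}$, on which $\Aut(m,s)$ acts.
\end{proof}

Fix $u\in A(k)$. The points of $\bt^\circ$ above its residues form a $\bW$-torsor over $k$. Let $\bL_u$ and $\bT_u$ be the corresponding twists of $\bL$ and $\bT$, and put
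$$\Pi=H^1(k,\bL_u).$$
This finite group has order prime to $p$, and is a product of $n$ factors. Since $\bT_u$ is unramified, valuation gives an isomorphism $H^1(F,\bT_u)\simeq\Pi$.

A class $\nu\in\Pi$ extends uniquely to the henselization of $A$ at $u$, and twists $\cM$ to a stack $\cM^\nu$ over it. The twist inherits the volume form and the $\bT_u$-torsor. Pulling this torsor back along $m\in\cM^\nu(F)$ gives a class $\res(m)\in\Pi$. For a lift $\tilde u\in A(\cO)$ of $u$ which lies in $A^\diamond(F)$, define
$$\vol_G(\tilde u;a,b)=\sum_{\substack{\sigma,\nu\in\Pi\\ a\nu+b\sigma=0}}\vol\{m\in\cM^\nu_{\tilde u}(F)\mid\res(m)=\sigma\}.$$

\begin{prop}\label{count}
There is a constant $c_u$, the same for $G$ and $G^\vee$, such that
$$\sum_{y\in\cY_{G,u}(k)}\frac{q^{-d(y)}}{|\Aut(y)|}=c_u\int\vol_G(\tilde u;a,\pm b)\,d\tilde u.$$
The sign depends on conventions but not on the group.
\end{prop}

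\begin{proof}
Consider the connecting map $\delta:(\bL_u\ot\Q/\Z)^{\Fr}\to\Pi$. It is surjective, with divisible kernel $\bL_u^{\Fr}\ot\Q/\Z$, and $\delta(x)$ is the class of the torsor of logarithms of $x$. A $k$-point of $\cY_{G,u}$ therefore consists of an element $x$, a point $m\in\cM_u^{\delta(x)}(k)$, and an automorphism $s$ of $m$, such that $ax+b\,s|_D=0$.

Given $\nu$ and $(m,s)$, we count the solutions $x$ with $\delta(x)=\nu$. There are none unless $a\nu+b\,\delta(s|_D)=0$. If this holds, there are $|\bL_u^{\Fr}/a|$ of them, by divisibility of the kernel. All of them are killed by $N$.

Now apply Lemma~\ref{orbifold} to $\cM^\nu$. By properness, all $F$-points over lifts of $u$ have integral image in the coarse space. The nontrivial eigenvalues of $s$ come in inverse pairs, so
$$w(s)=d+\tfrac12(\dim\cM+\dim\bc).$$

Suppose an $F$-point specializes to $(m,s)$. Its $\bT_u$-torsor extends over $\cO[\varpi^{1/N}]$, and inertia acts on the special fiber by $s|_D$. Thus the valuations of its sections over the maximal unramified extension of $F$ are, up to sign, the logarithms of $s|_D$. Hence $\res=\pm\delta(s|_D)$. Fubini's theorem gives the formula, with $c_u=|\bL_u^{\Fr}/a|\,q^{(\dim\cM+\dim\bc)/2}$. This number involves only ranks and dimensions, which agree for the two groups.
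\end{proof}

\subsection{Dehn filling and duality}

Fix $\tilde u$, and write $J$, $J^\vee$ and $\cP$ for the corresponding objects over $C_F$ and $F$. Our goal is the following.

\begin{thm}\label{dehn}
For all coprime pairs $(a_i,b_i)$, we have
$$\vol_G(\tilde u;a,b)=\vol_{G^\vee}(\tilde u;a,b).$$
\end{thm}

For a prime $\ell\neq p$, let $\cJ$ be the $\Z_\ell$-complex on $C_F$ whose reduction modulo $\ell^r$ is $[\ell^r:J\to J]$, in degrees $0$ and $1$. Away from the branch points, it is the twist of $\Lambda\ot\Z_\ell(1)$. Over any scheme mapping to $C_F$, there are Kummer sequences
\begin{equation}\label{kummer}
0\to H^{i-1}(J)^\wedge_\ell\to H^i(\cJ)\to T_\ell H^i(J)\to0.
\end{equation}
The next lemma is an \'etale form of the duality of generic Hitchin fibers of Donagi--Pantev~\cite{DP} and Chen--Zhu~\cite{CZ}.

\begin{lemma}\label{verdier}
We have $R\mathcal Hom(\cJ,\Z_\ell(2))\simeq\cJ^\vee$.
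\end{lemma}

\begin{proof}
Let $j$ be the inclusion of the complement of the branch points. The assertion is clear there. Let $K_\alpha$ be the strictly henselian local field at a branch point with root $\alpha$. The maximal bounded subgroup of $J(K_\alpha)$ is an extension of $T^{s_\alpha}$ by a uniquely divisible group, and the quotient by it is a lattice. By (H2), the integral points of $J$ are the preimage of $\ker(\alpha)\subset T^{s_\alpha}$. So $\cJ\to Rj_*j^*\cJ$ is an isomorphism on $\mathcal H^0$. On $\mathcal H^1$ it is the $\ell$-part of the inclusion
$$\pi_0(\ker\alpha)\subset\pi_0(T^{s_\alpha})$$
into the torsion of $R^1j_*j^*\cJ$.

We have $T^{s_\alpha}=\alpha^{-1}(\ker\alpha^\vee)$. So $\pi_0(T^{s_\alpha})$ has order two if $\alpha$ or $\alpha^\vee$ is divisible by two in its lattice, and is trivial otherwise. They cannot both be divisible. The subgroup $\pi_0(\ker\alpha)$ is nontrivial exactly when $\alpha$ is divisible. Thus at each branch point, one of $\cJ$ and $\cJ^\vee$ is the ordinary truncation of $Rj_*$ in degree zero, and the other is the truncation which also keeps the torsion in degree one. These two extensions are exchanged by Verdier duality \cite[Section~3.3]{BBD}.
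\end{proof}

Put $C^\circ=C_F\setminus D$ and $\partial=\coprod_i\Spec F((z_i))$. We combine Lemma~\ref{verdier} with Poincar\'e duality over $\overline F$ and local Tate duality for $F$. The result is that $C_F$ behaves like a closed four-manifold, and $C^\circ$ like a four-manifold with boundary $\partial$; compare~\cite{HS}. Precisely, the following are dual pairs of perfect complexes of $\Z_\ell$-modules:
\begin{equation}\label{duality}
\begin{array}{lcl}
R\Gamma(C_F,\cJ)&\text{and}&R\Gamma(C_F,\cJ^\vee)[4],\\
R\Gamma(C^\circ,\cJ)&\text{and}&R\Gamma_c(C^\circ,\cJ^\vee)[4],\\
R\Gamma(\partial,\cJ)&\text{and}&R\Gamma(\partial,\cJ^\vee)[3].
\end{array}
\end{equation}
These dualities are compatible with the triangle $R\Gamma_c(C^\circ)\to R\Gamma(C^\circ)\to R\Gamma(\partial)$.

We first treat the case in which all slopes are $(1,0)$. It is a version of the equality of volumes in~\cite{GWZ1,GWZ2}.

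\begin{lemma}\label{volume}
We have $\vol\cP(F)=\vol\cP^\vee(F)$.
\end{lemma}

\begin{proof}
The left side is the volume of the compact group $H^1(C_F,J)$, divided by the order of the finite group $H^0(C_F,J)$. By (H3), the pro-$p$ parts for $J$ and $J^\vee$ are isomorphic, compatibly with the measures. It remains to compare the $\ell$-parts for $\ell\ne p$.

Over $\overline F$, the rational cohomology of $\cJ$ vanishes in degree zero because the cameral curve is connected, and in degree two by duality. In degree one it is the rational Tate module $V_\ell$ of the abelian variety in (H2). Let $I$ be the inertia group of $F$. Then $R\Gamma(C_F,\cJ)$ is the fiber of $1-\Fr$ on a perfect complex with rational cohomology $V_\ell^I$ and $(V_\ell)_I(-1)$, in adjacent degrees. A polarization identifies the second space with the dual of the first.

The $F$-points of an abelian variety have finite torsion, so $1-\Fr$ is invertible on $V_\ell^I$. Hence the groups $H^i(C_F,\cJ)$ are finite, say of orders $h^i$. The alternating product of the $h^i$ is, up to inversion, the $\ell$-adic absolute value of
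$$\frac{\det(1-\Fr\mid V_\ell^I)}{\det(1-\Fr^{-1}\mid V_\ell^I)}=\pm\det(\Fr\mid V_\ell^I).$$
This is a unit, so the alternating product is one.

Write $\check h^i$ for the orders attached to $\cJ^\vee$. By \eqref{duality} we have $h^i=\check h^{5-i}$, and $h^0=\check h^0=1$ since $H^0$ is torsion-free. Therefore $h^2/h^1=\check h^2/\check h^1$. By \eqref{kummer}, the numbers $h^1$ and $h^2$ are the orders of the $\ell$-parts of $H^0(C_F,J)$ and $H^1(C_F,J)$.
\end{proof}

Next we describe the boundary. The torus $J|_\partial$ is $\bT_u$. For an unramified extension $F'$ of $F$, the group $F'((z))^\times$ is the product of $\varpi^\Z z^\Z$ and a cohomologically trivial group. Hence
$$H^1(\partial,J)=\Pi\times\Pi,$$
where $(\sigma,\nu)$ stands for the class $\varpi^\sigma z^\nu$. By \eqref{kummer}, the $\ell$-part of this group is $\Tors H^2(\partial,\cJ)$. The linking pairings from \eqref{duality} thus put $H^1(\partial,J)$ and $H^1(\partial,J^\vee)$ in perfect duality. Consider the subgroups
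$$S=\on{im}\big(H^1(C^\circ,J)\to H^1(\partial,J)\big),\qquad L_{a,b}=\{(\sigma,\nu)\mid a\nu+b\sigma=0\},$$
and their counterparts $S^\vee$ and $L^\vee_{a,b}$.

\begin{lemma}\label{lagrangian}
The annihilator of $S$ is $S^\vee$, and the annihilator of $L_{a,b}$ is $L^\vee_{a,b}$.
\end{lemma}

\begin{proof}
We work one prime $\ell$ at a time. Suppose a class in $H^2(C^\circ,\cJ)$ has torsion restriction to $\partial$. Then a multiple of it comes from $H^2_c(C^\circ,\cJ)$, hence from the finite group $H^2(C_F,\cJ)$. So the class is itself torsion. Together with \eqref{kummer}, this gives two descriptions of the $\ell$-part of $S$. It is the image of $\Tors H^2(C^\circ,\cJ)$, and it is also the kernel of
$$\Tors H^2(\partial,\cJ)\to\Tors H^3_c(C^\circ,\cJ).$$
By \eqref{duality}, the first description for $\cJ$ is dual to the second for $\cJ^\vee$. This proves the assertion about $S$.

For $L_{a,b}$ we may consider one puncture at a time. Since $a$ and $b$ are coprime, $L_{a,b}$ consists of the classes $\vartheta^\tau$ with $\tau\in\Pi$, where $\vartheta=\varpi^az^{-b}$. Adjoin to $F((z))$ the maximal unramified extension of $F$ and all $\ell$-power roots of $\vartheta$. The Galois group is $\Z_\ell(1)\rtimes\widehat\Z$, which has $\ell$-cohomological dimension two. Both $L_{a,b}$ and $L_{a,b}^\vee$ are inflated from torsion classes of this group. The linking pairing is computed by a cup product with values in $H^3(\Q_\ell/\Z_\ell(2))$, so it vanishes on them. Each of the two subgroups has order $|\Pi|$, so they are exact annihilators.
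\end{proof}

\begin{proof}[Proof of Theorem~\ref{dehn}]
By (H2), we have $\cM_{\tilde u}=\cP$. The $\bT_u$-torsor of the Kostant section is defined over $\cO$, so it is trivial by Lang's theorem. Thus $\res$ is given by restricting $J$-torsors to $D$.

The extensions across $D$ of a $J$-torsor on $C^\circ$ form a $\bL_u$-torsor. So an $F$-point of $\cM^\nu_{\tilde u}$ is a $J$-torsor on $C^\circ$ whose torsor of extensions is identified with $\nu$. Its class on $\partial$ is $(\res,\nu)$, up to a sign convention which at most replaces $b$ by $-b$ for both groups. Hence the set $\{m\in\cM^\nu_{\tilde u}(F)\mid\res(m)=\sigma\}$ is nonempty exactly when $(\sigma,\nu)\in S$. In that case it is a translate of the kernel of $\res$ on $\cP(F)$. If $v$ denotes the volume of this kernel, then
$$\vol_G(\tilde u;a,b)=v\,|S\cap L_{a,b}|.$$

By Lemma~\ref{lagrangian}, $S^\vee\cap L^\vee_{a,b}$ is the annihilator of $S+L_{a,b}$. Therefore
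$$\frac{\vol_G(\tilde u;a,b)}{\vol_{G^\vee}(\tilde u;a,b)}=\frac v{v^\vee}\cdot\frac{|S|\,|L_{a,b}|}{|\Pi|^2}=\frac{v\,|S|}{v^\vee\,|\Pi|}.$$
The right side does not depend on the slopes. When all slopes are $(1,0)$, the left side is one by Lemma~\ref{volume}.
\end{proof}

\begin{remark}
The last calculation is the familiar one, due to Greenberg and Wiles, for changing the local conditions in a pair of dual Selmer groups.
\end{remark}

\subsection{Application to Langlands duality}

\begin{proof}[Proof of Theorem~\ref{mirror theorem}]
Let $\cV_G^j$ be the $j$-th cohomology sheaf of the compactly supported direct image of $\Q_\ell[2d](d)$ along $\cY_G\to\bc^\circ$. We include the compactifications from Step 3 of the proof of Theorem~\ref{hamiltonian} among the data that are spread out. After shrinking the base ring, $\cV^j_G$ is then lisse and pure of weight $j$ on $\bc^\circ_k$. Its geometric monodromy is the representation of $\bW$ dual to $V_G^{-j}$.

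The trace of Frobenius on $\sum_j(-1)^j\cV^j_G$ at a point of $\bc^\circ(k)$ is the sum of the counts of Proposition~\ref{count} over all $u$ above that point. By Theorem~\ref{dehn}, it is the same for $G$ and $G^\vee$. This holds over every finite extension of $k$. By Chebotarev's theorem, the two alternating sums agree in the Grothendieck group. Different degrees have different weights, so $\cV_G^j$ and $\cV_{G^\vee}^j$ have the same semisimplification for each $j$. Restricting to the geometric fundamental group gives $V_G\simeq V_{G^\vee}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $N$ sufficiently divisible for both groups. Theorems~\ref{sign theorem} and~\ref{mirror theorem} give
\[\BPS_G(M)\simeq(V_G\ot\sgn)^{\bW}\simeq(V_{G^\vee}\ot\sgn)^{\bW}\simeq\BPS_{G^\vee}(M).\qedhere\]
\end{proof}

\begin{thebibliography}{BBDJS}

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, Faisceaux pervers. {\em Ast\'erisque} {\bf 100} (1982).

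\bibitem[BBBJ]{BBBJ} O. Ben-Bassat, C. Brav, V. Bussi and D. Joyce, A `Darboux theorem' for shifted symplectic structures on derived Artin stacks, with applications. {\em Geom. Topol.} {\bf 19} (2015).

\bibitem[BN]{BN} D. Ben-Zvi and D. Nadler, Loop spaces and representations. {\em Duke Math. J.} {\bf 162} (2013).

\bibitem[BT]{BT} M. Blau and G. Thompson, Chern--Simons theory on Seifert 3-manifolds. {\em JHEP} (2013), no.~9, 033.

\bibitem[BBDJS]{BBDJS} C. Brav, V. Bussi, D. Dupont, D. Joyce and B. Szendr\H oi, Symmetries and stabilization for sheaves of vanishing cycles. {\em J. Singul.} {\bf 11} (2015).

\bibitem[BDIKP]{BDIKP} C. Bu, B. Davison, A. Ib\'a\~nez N\'u\~nez, T. Kinjo and T. P\u adurariu, Cohomology of symmetric stacks. arXiv:2502.04253.

\bibitem[CZ]{CZ} T.-H. Chen and X. Zhu, Geometric Langlands in prime characteristic. {\em Compos. Math.} {\bf 153} (2017).

\bibitem[D]{D} B. Davison, BPS cohomology in geometry and representation theory. arXiv:2601.08004.

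\bibitem[DP]{DP} R. Donagi and T. Pantev, Langlands duality for Hitchin systems. {\em Invent. Math.} {\bf 189} (2012).

\bibitem[Fa]{Fa} G. Faltings, Stable $G$-bundles and projective connections. {\em J. Algebraic Geom.} {\bf 2} (1993).

\bibitem[FZ]{FZ} A. Fernandez Herrero and S. Zhang, Meromorphic Hodge moduli spaces for reductive groups in arbitrary characteristic. arXiv:2307.16755.

\bibitem[GWZ1]{GWZ1} M. Groechenig, D. Wyss and P. Ziegler, Mirror symmetry for moduli spaces of Higgs bundles via $p$-adic integration. {\em Invent. Math.} {\bf 221} (2020).

\bibitem[GWZ2]{GWZ2} M. Groechenig, D. Wyss and P. Ziegler, Geometric stabilisation via $p$-adic integration. {\em J. Amer. Math. Soc.} {\bf 33} (2020).

\bibitem[HS]{HS} D. Harari and T. Szamuely, Local-global questions for tori over $p$-adic function fields. {\em J. Algebraic Geom.} {\bf 25} (2016).

\bibitem[HLV]{HLV} T. Hausel, E. Letellier and F. Rodriguez-Villegas, Positivity for Kac polynomials and DT-invariants of quivers. {\em Ann. of Math.} {\bf 177} (2013).

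\bibitem[HV]{HV} T. Hausel and F. Rodriguez-Villegas, Cohomology of large semiprojective hyperk\"ahler varieties. {\em Ast\'erisque} {\bf 370} (2015).

\bibitem[HT]{HT} T. Hausel and M. Thaddeus, Mirror symmetry, Langlands duality, and the Hitchin system. {\em Invent. Math.} {\bf 153} (2003).

\bibitem[HK]{HK} R. Hotta and M. Kashiwara, The invariant holonomic system on a semisimple Lie algebra. {\em Invent. Math.} {\bf 75} (1984).

\bibitem[Je]{Je} L. Jeffrey, Extended moduli spaces of flat connections on Riemann surfaces. {\em Math. Ann.} {\bf 298} (1994).

\bibitem[JW]{JW} B. Jin and Z. Wang, Spectral reciprocity for reductive groups. arXiv:2611.34633.

\bibitem[Jor]{Jor} D. Jordan, Langlands duality for skein modules of 3-manifolds. {\em String-Math 2022}, Proc. Sympos. Pure Math., Amer. Math. Soc., 2024.

\bibitem[Joy]{Joy} D. Joyce, A classical model for derived critical loci. {\em J. Differential Geom.} {\bf 101} (2015).

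\bibitem[Ka]{Ka} \v S. Kaubrys, Cohomological Donaldson--Thomas theory for local systems on the 3-torus. arXiv:2409.16013.

\bibitem[K1]{K1} T. Kinjo, Decomposition theorem for good moduli morphisms. arXiv:2407.06160.

\bibitem[K2]{K2} T. Kinjo, Multiplicative dimensional reduction. arXiv:2511.16342.

\bibitem[KT]{KT} Y. Kojima and Y. Tachikawa, On homomorphisms from finite subgroups of $SU(2)$ to Langlands dual pairs of groups. Preprint, 2025.

\bibitem[Lu]{Lu} D. Luna, Adh\'erences d'orbite et invariants. {\em Invent. Math.} {\bf 29} (1975).

\bibitem[Mi]{Mi} J. Milnor, Whitehead torsion. {\em Bull. Amer. Math. Soc.} {\bf 72} (1966).

\bibitem[NS]{NS} F. Naef and P. Safronov, Torsion volume forms. arXiv:2308.08369.

\bibitem[N]{N} B. C. Ng\^o, Le lemme fondamental pour les alg\`ebres de Lie. {\em Publ. Math. IH\'ES} {\bf 111} (2010).

\bibitem[PTVV]{PTVV} T. Pantev, B. To\"en, M. Vaqui\'e and G. Vezzosi, Shifted symplectic structures. {\em Publ. Math. IH\'ES} {\bf 117} (2013).

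\bibitem[Si]{Si} C. Simpson, The Hodge filtration on nonabelian cohomology. {\em Algebraic geometry, Santa Cruz 1995}, Proc. Sympos. Pure Math. {\bf 62}, Amer. Math. Soc., 1997.

\end{thebibliography}
\end{document}
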